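\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{define}[thm]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\M{\mathcal M}
\def\D{\mathcal D}
\def\Hs{\mathcal H}
\def\Le{\mathcal L}
\def\tl{\mathbf t}
\def\hh{\tilde h}
\def\dd{\mathsf d}
\def\eps{\varepsilon}
\def\dist{\operatorname{dist}}
\def\dv{\operatorname{div}}

\title[Time slices of integral Brakke flows]{Rectifiability of the singular set in every time slice of an integral Brakke flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove a partial regularity theorem for weak mean curvature flow that holds at every time and needs no unit density hypothesis. Let integral $k$-varifolds move, in Brakke's sense, by mean curvature plus a smooth ambient field. Then each time slice is a smooth submanifold with locally constant multiplicity outside a closed, countably $(k-1)$-rectifiable set. The dimension and codimension are arbitrary, and $k-1$ is optimal. The proof uses a one-sided comparison of mass and tilt, a Carleman estimate and two frequency functions.
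\end{abstract}
\maketitle

\section{Introduction}

A Brakke flow is a family of $k$-varifolds in $\R^n$ that moves by mean curvature in a weak sense \cite{Bra}. Kasai and Tonegawa \cite[Theorem 3.2]{KT} proved its basic partial regularity theorem, allowing a transport term $u$ in a subcritical Lebesgue class. If the varifolds have unit density, then at almost every time the support is $C^{1,\varsigma}$ away from a closed $\Hs^k$-null set. This statement has three limitations. It excludes higher multiplicity, it says nothing about a prescribed time, and it gives no structure to the null set.

The purpose of this paper is to remove all three when $u$ is smooth, and in particular when $u=0$. We show that the singular set of \emph{every} time slice of an \emph{integral} flow is \emph{countably $(k-1)$-rectifiable}. For unit density flows, the null set of \cite{KT} is therefore countably $(k-1)$-rectifiable at almost every time. The examples of Section 10 show that the theorem fails for H\"older continuous $u$, and that it has to be stated for slices rather than in space-time.

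The difficulty lies at points with a multiple plane as a tangent flow. Nearby, the sheets may be joined by many small necks carrying most of the tilt, so that Lipschitz approximation loses the identities behind a frequency formula. A signed excess inequality shows that the loss has a favorable sign. We use it three times. First, it gives a Carleman estimate, by which the slice is smooth wherever smooth solutions approximate the flow to infinite order. Second, it makes a frequency relative to a center manifold almost monotone, at points of finite order where the flow approaches a plane at a power rate. Third, it controls a planar frequency at the remaining points. There the errors need not be summable over scales. We show that they are summable over the scales at which the Gaussian density ratio falls quickly, and at all other scales we use Huisken's exact formula \cite{Hui}. Each singular point then satisfies a square Dini condition relative to a family of $(k-1)$-planes.

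The unit density theory was developed further in \cite{Ton,ST,DGS}. For general multiplicity there are White's stratification \cite{Whi} and the parabolic rectifiability of the support, due to Liu and Workman \cite{LW}. Neither yields smoothness at points of higher multiplicity. The closest earlier results concern stationary integral varifolds. Naber and Valtorta \cite{NV} proved that the strata of non-flat points are rectifiable. Two preprints of OpenAI show that the whole singular set is $\Hs^k$-null \cite{O1} and has dimension at most $k-1$ \cite{O2}.

The signed excess inequality for stationary varifolds is \cite[Theorem 3.1]{O1}, and its use in a frequency argument also comes from \cite{O1,O2}. Center manifolds go back to Almgren and to De Lellis--Spadaro \cite{Alm,DS}; our local correction is a parabolic form of those in \cite{BDF,O1}. We also borrow the parabolic frequency of Poon \cite{Poon}, the planar frequency of Krummel--Wickramasekera \cite{KW}, the convex Carleman weights of Escauriaza--Fern\'andez \cite{EF}, and the control of flatness by pinching from \cite{NV,DMSV}. The energy of Section 5 is akin to the relative entropy of \cite{FHLS}.

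Section 2 fixes notation and Section 3 states the results. Section 4 proves the signed excess inequality and involves no time variable. Section 5 derives energy estimates relative to a moving graph, and Section 6 constructs center manifolds. Section 7 treats points of infinite order and Section 8 the frequencies. Section 9 completes the proofs, and Section 10 gives examples.

\section{Preliminaries}
\subsection{Basic notations}
Let $0<k<n$. We write
\[
P_r(z,t)=B_r(z)\times(t-r^2,t+r^2),\qquad P^-_r(z,t)=B_r(z)\times(t-r^2,t],
\]
omitting the center when it is the origin, and $\rho_\tau(z)=(4\pi\tau)^{-k/2}e^{-|z|^2/4\tau}$. A plane is identified with its orthogonal projection, and $\dv_SX=S\cdot\nabla X$. For an integral varifold $V$, we denote the weight by $\mu$, the tangent plane by $S$ and the mean curvature by $h$. Recall that $Sh=0$ a.e.\ \cite[Chapter 5]{Bra}.

A set is \emph{countably $(k-1)$-rectifiable} if countably many Lipschitz images of $\R^{k-1}$ cover it up to an $\Hs^{k-1}$-null set. For $k=1$ this means countable. The letter $\gamma$ denotes a positive exponent depending only on $k$, which may decrease from one occurrence to the next.

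\subsection{Two tools}
For a function or measure $g$ on $\R^k$ put $g_\tau=g*\rho_\tau$.

\begin{lemma}\label{hopf}
Let $g\in L^1\cap L^\infty(\R^k)$ and $A=\{x:\int_0^\tau g_t(x)\,dt\ge0\text{ for all }\tau>0\}$. Then $\int g\le\int_Ag^+$.
\end{lemma}
\begin{proof}
Let $A_j$ be the set where some partial sum of $\sum_{i\ge0}g_{i2^{-j}}$ is negative. Hopf's maximal ergodic theorem for positive $L^1$ contractions \cite{Hopf} says that $\int_{A_j}g\le0$. Each point outside $A$ lies in $A_j$ for all large $j$. By Fatou's lemma, $\int_{A^c}g^+\le\int g^-$.
\end{proof}

For $i\in\mathbb N$, let $\mathcal B_i$ consist of the balls $B$ of radius $r_B=e^{-i/2}$ centered on a maximal $r_B/10$-separated subset of $\R^n$. Put $\mathcal B=\bigcup\mathcal B_i$.

\begin{lemma}\label{rect}
Assign an affine $(k-1)$-plane $\Pi_B$ to each $B\in\mathcal B$. Then the set of $z$ with
\begin{equation}\label{dini}
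\sum_{B\in\mathcal B,\ B\ni z}r_B^{-2}\dist(z,\Pi_B)^2<\infty
\end{equation}
is countably $(k-1)$-rectifiable.
\end{lemma}
\begin{proof}
If $k=1$, the points for which all terms beyond a given generation are less than $10^{-4}$ form a discrete set. Let $k\ge2$. By \cite{DF}, a Borel set is countably rectifiable if all its closed subsets $K$ of finite $\Hs^{k-1}$ measure are. By exhaustion, assume that the sum is bounded on $K$ and that $\sigma=\Hs^{k-1}\lfloor K$ satisfies $\sigma(B_r(z))\le Cr^{k-1}$. Put $\beta^2(z,r)=\inf_\Pi r^{-k-1}\int_{B_r(z)}\dist(\cdot,\Pi)^2d\sigma$. Then
\[
\int\!\!\int_0^{1/2}\beta^2(z,r)\,\frac{dr}r\,d\sigma\le C\sum_B\int_Br_B^{-2}\dist(\cdot,\Pi_B)^2\,d\sigma<\infty .
\]
By \cite{AT}, finiteness of the inner integral $\sigma$-a.e.\ implies that $K$ is rectifiable.
\end{proof}

\section{Assumptions and main result}
\subsection{Assumptions}
Let $\{V_t\}_{0\le t<t_*}$ be $k$-varifolds in an open set $U\subset\R^n$, with weights $\mu_t$.
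\begin{itemize}
\item[(H1)] $V_t$ is integral for a.e.\ $t$.
\item[(H2)] $\mu_t(B_r(z))\le E_1r^k$ whenever $B_r(z)\subset U$.
\item[(H3)] $u\in C^\infty(U\times(0,t_*);\R^n)$.
\item[(H4)] The mean curvature exists for a.e.\ $t$ and lies in $L^2_{loc}(d\mu_tdt)$. For $0<t_1<t_2<t_*$ and $C^1$ functions $\varphi\ge0$ with compact support in space,
\[
\mu_t(\varphi)\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\partial_t\varphi+(\nabla\varphi-\varphi h)\cdot(h+S^\perp u)\,d\mu_tdt .
\]
\end{itemize}

\subsection{Remarks on the assumptions}
These are the assumptions of \cite{KT}, with integrality in place of unit density and with $u$ smooth. We recall some standard consequences \cite{KT,Whi}. Locally,
\begin{equation}\label{mass}
\mu_t(\varphi^2)\Big|_{t_1}^{t_2}+\frac12\int_{t_1}^{t_2}\!\!\int\varphi^2|h|^2\le C\|\varphi\|_{C^1}^2(t_2-t_1).
\end{equation}
So the left limit $\mu_{t-}$ always exists, and $t\mapsto\mu_t$ is continuous off a countable set. Let $\M$ be the support of $d\mu_tdt$ and let $\M_t$ be its slice.

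Move a point of $\M$ to $(0,0)$, let $\chi$ be a fixed cutoff equal to one near $0$, and put $\Theta(\tau)=\mu_{-\tau}(\chi\rho_\tau)$. Huisken's formula reads
\begin{equation}\label{huisken}
\frac d{d\tau}\big(\Theta(\tau)+C\tau\big)\ge\int\Big|h+\frac{S^\perp z}{2\tau}+\frac{S^\perp u}2\Big|^2\chi\rho_\tau\,d\mu_{-\tau}.
\end{equation}
The density $\Theta(0+)$ is at least one. Parabolic rescalings subconverge, together with their supports, to integral tangent flows with $u=0$, which are self-similar for $t<0$.

\subsection{Main result}
\begin{define}
A point of $\M_t$ is \emph{slice regular} if, in a neighborhood of it, $\M_t$ is a smooth embedded $k$-dimensional submanifold and $\mu_{t-}=Q\,\Hs^k\lfloor\M_t$ for some $Q\in\mathbb N$. The other points form the relatively closed set $\operatorname{Sing}_t$.
\end{define}

\begin{thm}\label{main}
Under (H1)--(H4), $\operatorname{Sing}_t$ is countably $(k-1)$-rectifiable for every $t\in(0,t_*)$.
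\end{thm}

\begin{cor}\label{unit}
Suppose also that $V_t$ has unit density for a.e.\ $t$. Then, for a.e.\ $t$, the points of $\operatorname{spt}\mu_t$ that are not regular in the space-time sense of \cite[Definition 3.1]{KT} form a countably $(k-1)$-rectifiable set.
\end{cor}

\section{Signed excess for fixed time}

For a union of graphs with small slope, the area excess is about half the tilt. In this section we show that for integral varifolds it is not noticeably larger. Since time slices are not stationary, we cannot quote \cite[Theorem 3.1]{O1}, and we give a full proof. Lemma \ref{const}, the induction on the multiplicity, the contact points of a heat potential and the clipped height moment all appear in \cite{O1}. The packing argument there is replaced by the two-point identity in Lemma \ref{flux}.

Let $T=\R^k\times\{0\}$ and $z=(x,y)$. In this section $B_r(x)\subset\R^k$, and a subset of $\R^k$ also stands for the cylinder over it. Let $V$ be an integral varifold over $B_2$ with finite mass and first variation. For $Q\in\mathbb N$ define
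\[
\tl=S^\perp\cdot T,\quad \nu=T_\#(\tl\mu),\quad e=T_\#\mu-Q\Le^k\lfloor B_2,\quad \D=e-\tfrac12\nu,\quad \omega=|e|+\nu .
\]
If $\mathrm J$ is the Jacobian of $T$ on $S$, the area formula gives an integer-valued $N$ with
\begin{equation}\label{jac}
T_\#(\mathrm J\mu)=N\Le^k,\qquad 0\le1-\mathrm J\le\tl,\qquad|1-\mathrm J-\tl/2|\le C\tl^2 .
\end{equation}

Let $\mathcal F$ be the class of nondecreasing functions $F$, defined near $+\infty$, such that $F(X)\le\sqrt X$ and every iterate of $F$ eventually exceeds $\log X$. It contains $\sqrt X$, and its members outgrow all powers of $\log X$. If $F\in\mathcal F$, then $\exp\circ F^{\circ j}\circ\log\in\mathcal F$ for every $j$. Call $\zeta$ a \emph{test function} if $0\le\zeta\in C^2_c(B_1)$ and $\|\zeta\|_{C^2}\le1$.

\begin{thm}\label{signed}
For each $Q$ there is $F\in\mathcal F$ as follows. If $E$ is small, $\omega(B_2)\le E$ and $\|\delta V\|(B_2)\le E^{100k}$, then $\D(\zeta)\le E/F(1/E)$ for all test functions $\zeta$.
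\end{thm}

\begin{lemma}\label{const}
Let $\mu(B_2)\le C_0$ and $\eps=\nu(B_2)+\|\delta V\|(B_2)$. Then there is an integer $Q'\ge0$ with $|T_\#\mu-Q'\Le^k|(\overline B_1)\le C(C_0)\eps$.
\end{lemma}
\begin{proof}
We may assume $\eps$ small. Horizontal variations and \eqref{jac} give $\nabla N=\dv A+b$, for measures $A,b$ of mass $O(\eps)$. Let $v=\Delta^{-1}\dv(\dv A+b)$. Then $N-v$ is harmonic. Its gradient is $O(\eps)$ as a distribution, hence pointwise in $B_{3/2}$.

Take a cutoff $\chi\in C_c^\infty(B_{3/2})$ equal to one on $B_1$, and put $\bar N=\int\chi N/\int\chi$. Since $\langle v,\chi\rangle=O(\eps)$, the Calder\'on--Zygmund weak type estimate, applied after mollification, gives
\[
\Le^k(B_{3/2}\cap\{|N-\bar N|>a\})\le C\eps/a .
\]
Taking for $a$ a large multiple of $\eps$, we find an integer $Q'$ within $C\eps$ of $\bar N$. Taking $a=1/2$, we get $N=Q'$ off a set of measure $C\eps$. Hence $\int\chi|N-Q'|=\int\chi(N-Q')+2\int\chi(Q'-N)_+\le C\eps$.
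\end{proof}

From now on assume the hypotheses of Theorem \ref{signed}, and put $L=\log(1/E)$. By monotonicity and Besicovitch's theorem, all points over $B_{7/4}$ outside a set of mass $CE^{100k}$ have mass at least $cr^k$ in each ambient ball of radius $r\le1/4$ about them. We call these points \emph{dense}. Except in the first step of Lemma \ref{flux}, we use only lengths above $E^2$ and Gaussians with $\tau\le L^{-2}$. So $\delta V$, the non-dense points and $\partial B_2$ contribute $O(E^{50})$. We suppress these errors, which are far below all the quantities compared.

Fix $x$, integrate in $z'=(x',y')$, and put $X=x'-x$, $\partial_s=\tau\partial_\tau$ and
\[
w=\tau e_\tau(x),\qquad D=\tau\nu_\tau(x),\qquad R=\tfrac14\int|S^\perp X|^2\rho_\tau(X)\,d\mu .
\]
For $\xi=\xi(y')$, the variations $\xi\nabla\rho_\tau$ and $\rho_\tau\nabla\xi$ give
\begin{equation}\label{gauss}
\begin{split}
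\partial_s\!\int\xi\rho_\tau\,d\mu&=\int\Big[\xi\Big(\frac{|S^\perp X|^2}{4\tau}-\frac\tl2\Big)-\frac12\nabla\xi\cdot S^\perp X\Big]\rho_\tau\,d\mu,\\
-\frac12\int\nabla\xi\cdot S^\perp X\,\rho_\tau\,d\mu&=\tau\int S\cdot\nabla^2\xi\,\rho_\tau\,d\mu,\qquad\quad \partial_sw=\tau\D_\tau+R .
\end{split}
\end{equation}
Let $\varphi$ be a cutoff between $B_{1/2}$ and $B_1$, let $0\le\xi\le1$, and put $\mathfrak m(r)=r^{-k}\int\xi^2\varphi^2(X/r)\,d\mu$. The variation $\xi^2\varphi^2X$ gives
\begin{equation}\label{ode}
|r\mathfrak m'(r)|\le Cr^{-k}\nu(B_r(x))+C\operatorname{Lip}(\xi)\big(\mathfrak m(r)\,r^{2-k}\nu(B_r(x))\big)^{1/2}.
\end{equation}
Finally, suppose $e_\tau(x)\le\lambda$ with $\lambda$ small, and let $r^2=\tau\log(1/\lambda)/50$. Then
\begin{equation}\label{loc}
\begin{gathered}
\text{either }\ \D_\tau(x)\le\lambda^{1/4}\omega_{2\tau}(x),\\
\text{or }\ \omega_{2\tau}(x)\le\lambda^{3/4}\ \text{ and so }\ \omega(B_{9r}(x))\le\lambda^{1/2}r^k .
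\end{gathered}
\end{equation}
In both cases the exterior of $B_{r/2}(x)$ contributes at most $\lambda^\gamma\omega_{2\tau}(x)$ to $\omega_\tau(x)$.

The next lemma is stated after rescaling a small ball to $B_1$. A height $y$ is \emph{$d$-heavy} if $\mu\{|x'|<2,\ |y'-y|<2d\}\ge\theta$, where $\theta$ is a small dimensional constant.

\begin{lemma}\label{heavy}
Let $\omega(B_3)\le W\le1$, $\ell\ge1$ and $d\ge e^{-\ell}$. If $(x,y)$ is dense, $|x|<1$ and $y$ is not $d$-heavy, then $r^{2-k}\nu(B_r(x))\ge cd^2/\ell^2$ for some $r\in[d,1]$. Such points have total mass at most $C(W\ell^2/d^2)^{1+2/k}+CW$. There are none if $d^{k+2}\ge CW\ell^2$.
\end{lemma}
\begin{proof}
Let $\xi$ cut off between distances $d$ and $2d$ from $y$. Then $\mathfrak m(d)\ge2\theta$. If there were no such $r$, integration of \eqref{ode} would give $\mathfrak m(1)\ge\theta$. The radius found satisfies $d^k\le r^k\le CW\ell^2/d^2$. A Besicovitch subfamily has $\sum r_i^{k-2}\le CW\ell^2/d^2$, and the mass over its union is at most $C\sum r_i^k+W$.
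\end{proof}

\begin{lemma}\label{flux}
Let $E^{1/2}\le r\le E^{1/4}$, let $\lambda\ge E^{1/4}$ be small, and let $\Omega=\{x\in B_{3/2}:\omega(B_{8r}(x))\le\lambda r^k\}$. Then $|\D|(\Omega)\le\lambda^\gamma r\sqrt E$.
\end{lemma}
\begin{proof}
Let $\Omega'$ be the $r$-neighborhood of $\Omega$. At a Lebesgue point $x\in\Omega$ with $N(x)\ne Q$, take the largest $a\le r$ with $\omega(\overline B_a(x))\ge\lambda_0a^k$, where $\lambda_0$ is a small constant. Then $a\ll r$, and Lemma \ref{const} gives $(\nu+a\|\delta V\|)(B_{2a}(x))\ge ca^k$. By Cauchy--Schwarz,
\[
\omega(B_{10a}(x))\le Ca^k\le C\int_{B_{2a}(x)}\tl^2d\mu+C\|\delta V\|(B_{2a}(x)).
\]
Vitali's lemma and \eqref{jac} yield $|\D|(\Omega)\le C\int_{\Omega'}\tl^2d\mu$.

Put $\sigma=2\lambda^{1/(k+3)}r$. Let $\psi$ be smooth, odd, bounded and increasing, with $\psi'\ge1$ on $[-1,1]$. Let $\phi$ be an even cutoff between $B_2$ and $B_3$. For a vertical unit vector $v$ put $G(z)=\sigma\psi(v\cdot y/\sigma)r^{-k}\phi(x/r)$.

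Let $\chi(x)$ be a fixed cutoff between $B_{7/4}$ and $B_2$, multiplied by $\min\{1,\dist(x,A)/r\}$, where $A=\{x:\omega(B_{3r}(x))\ge r^k\}$. Then $\chi=1$ within $3r$ of $\Omega$, and $\mu(B_{3r}(x))\le Cr^k$ where $\chi(x)\neq0$. The $r$-neighborhood of $A$ has mass at most $CE$.

Integrate over pairs $z,z'$, evaluating $G$ at $z-z'$. Since $(S-S')^2=S^\perp S'+S'^\perp S$ and $\nabla G$ is even, symmetry and the first variation in $z$ give
\[
\iint\chi\chi'\,v\cdot(S-S')^2\nabla G=2\iint\chi\chi'\dv_S(G\,S'^\perp v)=-2\iint\chi'G\,\nabla\chi\cdot SS'^\perp v .
\]
The right side is $O(\sigma\sqrt E+\sigma E/r)$. The horizontal part of $\nabla G$ contributes $O(\sigma E/r)$ to the left side. The vertical part contributes the nonnegative term $\iint\chi\chi'\psi'r^{-k}\phi\,|(S-S')v|^2$.

By Lemma \ref{heavy}, for each dense $z$ over $\Omega'$ the points $z'$ with $|x-x'|<2r$, $|y-y'|<\sigma$ and $\tl'\le C\lambda$ have mass at least $cr^k$. Summing over an orthonormal basis of vectors $v$, we get $\int_{\Omega'}(\tl-C\lambda)_+d\mu\le C\sigma\sqrt E$. Thus $\int_{\Omega'}\tl^2d\mu\le C\lambda E+C\sigma\sqrt E$.
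\end{proof}

We now argue by induction. Let $F\in\mathcal F$ serve in Theorem \ref{signed} for all multiplicities less than $Q$; for $Q=1$ take $F=\sqrt X$. In the next lemma a ball of radius between $E^{1/2}$ and $E^{1/4}$ has been rescaled to $B_1$.

\begin{lemma}\label{split}
There is $\gamma_0=\gamma_0(k)>0$ as follows. Let $K$ be large, $\ell\le\min\{K^{\gamma_0},\sqrt L\}$, $e^{-2\ell}\le W\le K^{-2}$, $\omega_8(0)\le W$ and $\sigma\ge K\sqrt W$. Let $\mathcal C$ be a $\sigma$-separated set of heights such that
\[
\mu\{|x|<2,\ \dist(y,\mathcal C)>\sigma/30\}<\theta,\qquad \mu\{|x|<1,\ |y-a|<\sigma/8\}\ge c\quad(a\in\mathcal C).
\]
Let $\nu^*$ be the part of $\nu$ coming from $\{\dist(y,\mathcal C)>\sigma/4\}$. If $\#\mathcal C=1$, then $\nu^*(B_{1/2})\le K^{-\gamma}W$. If $\#\mathcal C\ge2$, then for test functions $\zeta$,
\[
\D(\zeta)+c\,\ell^{-1}\nu^*(\zeta)\le\eta W,\qquad \eta=F(K^\gamma)^{-1/2}.
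\]
\end{lemma}
\begin{proof}
Let $\mathcal C=\{0\}$. Use the variation $\varphi^2(x)\vartheta(|y|)y$, with $\vartheta$ increasing from $0$ at $\sigma/8$ to $1$ at $\sigma/4$, and cut it off where there are no dense points. It bounds $\nu^*(B_{1/2})$ by $C\int|y|^2d\mu$, taken over the dense points with $|x|<1$ and $|y|>\sigma/8$. Such a height $y$ is not $|y|/4$-heavy, so Lemma \ref{heavy} gives the first claim.

Let $\#\mathcal C\ge2$. Put $\tau'=KW$, $b=K^{1/2}W$ and $\psi=-\int_{\tau'}^1\D_\tau\,d\tau$. On $B_2$, by \eqref{gauss},
\begin{equation}\label{pot}
\Delta\psi=\D_{\tau'}-\D_1,\qquad\psi=w(\tau')+\int_{\tau'}^1R\,\frac{d\tau}\tau+O(W),\qquad\|\psi\|_{L^{1+1/k}}\le CW .
\end{equation}
Let $G$ be smooth and concave, equal to the identity below $b$ and constant above $2b$. Put $\beta=G'(\psi)\D_{\tau'}^--G''(\psi)|\nabla\psi|^2\ge0$. Then
\[
\Delta G(\psi)=G'(\psi)(\D_{\tau'}^+-\D_1)-\beta .
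\]
Testing this with a cutoff gives $\int_{B_{3/2}}\beta\le CW$. We also have $\int_{B_1}(\psi-b)_+\le K^{-\gamma}W$ and $\Le^k(B_1\cap\{\psi>b\})\le K^{-\gamma}$. So testing with $\zeta$ gives
\begin{equation}\label{kato}
\D(\zeta)+\int\zeta\beta\le\int_{\{\psi\le2b\}}\zeta\,\D_{\tau'}^++K^{-\gamma}W .
\end{equation}

{\bf Estimate for the right side.} Let $\psi(x)\le2b$ and $\D_{\tau'}(x)>0$. Then $w(\tau')>0$, so $w(\tau')$ and $\int R\,d\tau/\tau$ are both at most $Cb$. Apply \eqref{loc} with $\lambda=CK^{-1/2}$. Only its second alternative needs attention.

For $a\in\mathcal C$, let $\xi$ cut off between distances $\sigma/8$ and $\sigma/4$ from $a$, and let $m(\tau)=\int\xi^2\rho_\tau d\mu$. By \eqref{gauss}, $\partial_sm\le R/\tau+C\sqrt{Rm}/\sigma$. Since $m(1)\ge c$, also $m(\tau')\ge c/2$. Thus the heights near each $a$ carry mass at least $c\tau'^{k/2}$ over $B_{r/2}(x)$.

The dense heights over $B_{8r}(x)$ lie in a bounded number of balls of radius $2r\ll\sigma$. So we can cut $V$ along a sphere about one $a$, of radius between $\sigma/4$ and $\sigma/2$, within a shell of width $r$ free of dense points. By slicing \cite[4.10]{All}, the two pieces have negligible first variation. Lemma \ref{const} assigns to them positive integers with sum $Q$, and bounds their measures $\omega$ on $B_{2r}(x)$ by $C\omega(B_{4r}(x))$. Apply the inductive hypothesis to both pieces and to a truncation of $\rho_{\tau'}$. The normalized $C^2$ norm of the latter is a power of $\log K$. We obtain
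\[
\D_{\tau'}(x)\le\eta\big(\omega_{2\tau'}(x)+r^{-k}\omega(B_{4r}(x))+W\big).
\]
So the right side of \eqref{kato} is at most $C\eta W$.

{\bf Estimate for $\nu^*$.} Let $(x,y)$ be dense, with $|x|<1$ and $\dist(y,\mathcal C)>\sigma/4$. Fix a large constant $C_1$. By Lemma \ref{heavy} there is a largest $r\le1$ with $r^{2-k}\nu(\overline B_r(x))\ge C_1b$. It satisfies $\sigma/16\le r\le CK^{-1/2k}$.

For $x''\in B_r(x)$, the integral in \eqref{pot} is at least $cr^{-k}\int_{\overline B_r(x)}|S^\perp(x'-x'')|^2d\mu(z')$. This is a nonnegative quadratic polynomial in $x''$ with Laplacian at least $cC_1b/r^2$. It therefore exceeds $b$ on half of $B_r(x)$. Denoting averages by $\operatorname{av}$, we get
\[
b/3\le\operatorname{av}_{B_r(x)}G(\psi)+\operatorname{av}_{B_r(x)}\tau'\omega_{\tau'} .
\]
For $r_1=K^{-1/4k}$ we have $\operatorname{av}_{B_{r_1}(x)}G(\psi)\le CK^{1/4}W$. Also $-\Delta G(\psi)\le\beta+CW$. Put $\beta'=\beta+K^{-1}\omega_{\tau'}$. Green's formula between the radii $r$ and $r_1$ gives $r'\in[r,r_1]$ with
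\[
\int_{B_{r'}(x)}\beta'\ge c\,\ell^{-1}b\,r'^{k-2}\ge c\,\ell^{-1}\nu(\overline B_{r'}(x)).
\]
By Besicovitch's theorem, $c\ell^{-1}\nu^*(\zeta)\le\int_{B_{3/2}}(\zeta+2r_1)\beta'\le\int\zeta\beta+K^{-\gamma}W$. Insert this in \eqref{kato}. Constant factors are absorbed by the choice of $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{signed}]
Fix a large $j_*=j_*(n,Q)$ and a small $\gamma_1=\gamma_1(k)$. Define
\[
\ell_0=L,\qquad\ell_j=F(\ell_{j-1}^{\gamma_1})^{\gamma_1},\qquad\ell_*=\ell_{j_*+2},\qquad\eps=e^{-\ell_*},
\]
and put $W_1=\eps^{-2k}E$ and $\tau_0=r_0^2=W_1/\eps$. The number $\ell_*$ exceeds an iterate of $F$ at $L$. Hence $\eps$ is smaller than every power of $1/L$, and it suffices to prove $\D(\zeta)\le C\eps E$.

{\bf Contact points.} Apply Lemma \ref{hopf} to $\mathbf 1_{\{\zeta>a\}}(\D-\eps\omega)_{\tau_0}$ and integrate in $a$. The strips $\{a<\zeta\le a+\eps\}$ contribute at most $\eps E$. Outside them, the indicator has a negligible effect up to time $\eps^3$. Thus $\D(\zeta)\le C\eps E+\int_A\D_{\tau_0}$, where $A$ is the set of $x\in B_1$ with $\D_{\tau_0}(x)>0$ and
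\begin{equation}\label{contact}
P:=\int_{\tau_0}^\tau\D_t(x)\,dt\ge\eps\int_{\tau_0}^\tau\omega_t(x)\,dt\qquad(\tau_0\le\tau\le\eps^3).
\end{equation}
We claim that $e_{\tau_0}\le\eps^B$ on $A$, for any fixed $B$ and small $E$. For large $B$, \eqref{loc} and Lemma \ref{flux} then give $\int_A\D_{\tau_0}\le\eps E$, as required.

Suppose that the claim fails at $x_0\in A$. Put $s=\log(\tau/\tau_0)$, $I(s)=\int_0^sD$ and $U=w-P$. By \eqref{gauss},
\[
U=w(0)+\int_0^sR>0,\qquad P'=P+U-D/2,\qquad w(0)>\eps^{B}\tau_0 .
\]
Since $P\le w$, \eqref{contact} at $\tau=\eps^3$ shows that $\tau\omega_\tau(x_0)\le W_1$ for $\tau_0\le\tau\le1$. Lemma \ref{const} therefore applies, with the integer $Q$, on all balls about $x_0$ of radius at least $r_0$. It gives $\tau\omega_\tau(x_0)\le CI(s+C)$.

{\bf Choice of heights.} Put $d=\ell_*^2I(\ell_*)^{1/2}$. Let $\mathcal C_*$ be a maximal $4d$-separated set of heights that are $d$-heavy for $B_{r_0}(x_0)$. Then $\#\mathcal C_*\le j_*$. By Lemma \ref{heavy}, the heights that are not heavy carry mass $o(r_0^k)$.

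For $\ell_*\le\ell\le\ell_1$ put $d(\ell)=\ell^3I(2\ell)^{1/2}$. Integrating \eqref{ode}, we obtain for $4r_0\le r\le e^{2\ell/3}r_0$
\begin{equation}\label{carry}
\begin{split}
\mu\{x\in B_r(x_0),\ \dist(y,\mathcal C_*)>d(\ell)\}&=o(r^k),\\
\mu\{x\in B_r(x_0),\ |y-a|<d(\ell)\}&\ge cr^k\qquad(a\in\mathcal C_*).
\end{split}
\end{equation}
Now apply Lemma \ref{heavy} on $B_{\ell_*r_0}(x_0)$. The Gaussian tail outside this ball is $e^{-c\ell_*^2}\ll\eps^B$. This gives
\begin{equation}\label{poinc}
\int\min\{\dist(y,\mathcal C_*),r_0\}^2\rho_{\tau_0}\,d\mu\le C\ell_*^k\,d(\ell_*)^2 .
\end{equation}

Put $\sigma_j=\ell_{j-1}^{1/10}I(2\ell_j)^{1/2}$. This sequence decreases, and $\sigma_j^2\le L^2\eps\tau_0$. Let $j\le j_*$ be the largest integer for which $\mathcal C_*$ has a $\sigma_j$-separated subset $\mathcal C$ with $j$ elements. Then $\mathcal C_*$ lies within $\sigma_{j+1}$ of $\mathcal C$. Write $\ell=\ell_j$ and $\sigma=\sigma_j$, and let $D^*$ be the part of $D$ coming from $\{\dist(y,\mathcal C)>\sigma/4\}$.

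For $0\le s\le\ell$, \eqref{carry} allows us to use Lemma \ref{split} on $B_{\ell\sqrt\tau}(x_0)$. We take $K=c\ell_{j-1}^{1/10}$ and $W=CI(s+3\log\ell)/\ell^2\tau$, and test with a truncation of $\rho_\tau$. For $j\ge2$ and small $\gamma_1$, the result is $P'+c\ell^{-1}D^*\le\ell^{-10}I(s+3\log\ell)$. Since $P\ge0$,
\begin{equation}\label{far}
\int_0^sD^*\le\ell^{-7}I(s+3\log\ell)\qquad(0\le s\le\ell).
\end{equation}
For $j=1$ the same follows from the first claim of that lemma.

{\bf Growth.} Let $\Gamma=\vartheta(\dist(y,\mathcal C))^2$. Here $\vartheta$ is the identity up to $\sigma/4$ and constant beyond $\sigma/3$, with $0\le\vartheta'\le1$ and $|\vartheta''|\le C/\sigma$. By \eqref{poinc}, $\int\Gamma\rho_{\tau_0}d\mu\le H_0:=C\sigma_{j+1}^2$. Put $H=H_0+2I$.

Use \eqref{gauss} with $\xi=\Gamma$, noting that $|\nabla\Gamma|^2\le4\Gamma$. It gives $(D+O(D^*))^2\le R\int\Gamma\rho_\tau d\mu$, and with \eqref{far} it gives $\int\Gamma\rho_\tau d\mu\le H+\ell^{-6}I(s+3\log\ell)$. Hence, for all $\lambda\in[0,1]$,
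\begin{equation}\label{lin}
U'\ge2\lambda D-\lambda^2H-\mathsf r,\qquad\mathsf r\ge0,\qquad\int_0^s\mathsf r\le\ell^{-4}I(s+3\log\ell).
\end{equation}
Let $a=\ell^{-1/2}$ and $\mathsf M=\max_{[0,\ell]}e^{-4as}H$. Since $\ell W_1\le e^{C\ell_*}H_0\le e^{a\ell}H_0$, we have $I(s+3\log\ell)\le C\mathsf Me^{4as}$ on $[0,\ell]$.

Put $Z=U-aH+4aP$. By \eqref{lin} with $\lambda=2a$ and by $P\ge0$, we have $Z'\ge4aZ-\mathsf r$. Moreover $Z(\ell)\le W_1$. Integrating backwards gives $U\le aH+\ell^{-3}\mathsf Me^{4as}$. Together with \eqref{lin},
\[
2\lambda I(s)\le aH(s)+\lambda^2\int_0^sH+2\ell^{-3}\mathsf Me^{4as}.
\]
For $\lambda=2a$ this reads $H\le2H_0+4a\int_0^sH+2\ell^{-5/2}\mathsf Me^{4as}$. Gronwall's lemma gives $\mathsf M\le3H_0$. For $s=2\ell_{j+1}$ and $\lambda=\sqrt{a/s}$ we then get
\[
I(2\ell_{j+1})\le C\sqrt{a\ell_{j+1}}\,H_0\le C\ell_j^{-1/20}\ell_{j+1}^{1/2}\,I(2\ell_{j+1}).
\]
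This is a contradiction for large $L$.
\end{proof}

\section{Energy estimates}

We now compare the flow with a smooth moving graph. The main result is Proposition \ref{energy}. It says that, in any multiplicity, the displacement satisfies the quadratic identities of the heat equation up to small errors, two of them as inequalities. We work at scales where $u$ and sufficiently many of its derivatives are small. Constants may depend on $E_1$.

Fix $m=30.5$ and a small $\kappa_0$. The norms $\|\cdot\|_l$ are parabolic H\"older norms. A smooth family $M=\{M_t\}$ is a \emph{$\kappa$-graph} in a cylinder if the following holds after scaling the radius to one. Over some plane, $M$ is the graph of a map $g$ whose derivatives up to order $m$ are at most $\kappa$, and $\|u\|_m\le\kappa$. The flow is \emph{within $\delta$} of $M$ if, in these units, $\M$ has vertical distance at most $\delta$ from $M$. It is \emph{$Q$-sheeted} in $P_r(z,t)$ if the density ratio of $B_{r/2}(z)$ is within $1/2$ of $Q$ at all times of the cylinder. Below, $\delta$ is always small and $\kappa\le\kappa_0$.

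Let $P$, $h_M$ and $v$ be the tangent plane, mean curvature and normal velocity of $M$. Its \emph{residual} is $f=v-h_M-P^\perp u$, and $M$ is a \emph{solution} if $f=0$. For a cylinder $\mathbf P$, let $\dd(\mathbf P)$ be the infimum of those $\delta$ for which the flow is within $\delta$ of a solution that is a $\kappa_0$-graph. Thus $r\,\dd(P_r^-)$ is nondecreasing. Schauder theory and the contraction principle give two standard facts.
\begin{itemize}
\item[(P1)] Given a $\kappa_0$-graph $g$ and a small $\xi$, there is a solution $g'$ with initial value $g+\xi$ and $\|g'-g\|_m\le C(\|f\|_{m-2}+\|\xi\|_m)$. It is defined on the same time interval, away from the lateral boundary. One cuts off the data and solves on $\R^k$, so repeated use costs no further domain.
\item[(P2)] Two solutions satisfy $\|g-g'\|_l\le C_l\|g-g'\|_{L^1}$ away from the parabolic boundary.
\end{itemize}

Let $p=\pi(z,t)$ be the nearest point on $M_t$. Objects on $M$ are pulled back by $\pi$. On them, $\nabla,\dv,\Delta$ are intrinsic and $\partial_t$ is the normal time derivative. Define
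\begin{gather*}
y=z-p,\qquad\tl=S^\perp\cdot P,\qquad\hh=h-S^\perp h_M,\\
e_t=\pi_\#\big((1+h_M\cdot y)\mu_t\big)-Q\,\Hs^k\lfloor M_t,\qquad\D_t=e_t-\tfrac12\pi_\#(\tl\mu_t).
\end{gather*}
The Jacobian of $\pi$ on $S$ is $(1+h_M\cdot y)(1-\tl/2)+O(\tl^2+\kappa|y|^2)$. On ambient functions let $\Box=\partial_t-\dv_S\nabla+S^\perp u\cdot\nabla$. Differentiating $\pi$ gives
\begin{equation}\label{sub}
\dv_Sy=\tl-h_M\cdot y+\mathsf e,\qquad\Box\tfrac12|y|^2=-\tl-y\cdot f+\mathsf e,
\end{equation}
where $\mathsf e$ stands for $O(\kappa|y|(\sqrt\tl+|y|))$.

\begin{lemma}\label{fixed}
There is $\gamma_2=\gamma_2(k)>0$ as follows. Suppose that, at a time when $V_t$ is integral, the flow is within $\delta$ of a $\kappa$-graph in $B_1$ and $\int_{B_1}|h|^2\le\delta^{-\gamma_2}$. Put $M'=M_t\cap B_{1-\delta^{\gamma_2}}$. Then, for some integer $Q\ge0$, we have $|e_t|(M')\le C\delta^{\gamma_2}$ and
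\begin{align*}
|e_t|(M')&\le C\int_{B_1}\tl+|y|^2+\delta^{2\gamma_2}|\hh|^2,\\
\D_t(\zeta)&\le C_A\|\zeta\|_{C^1}\int_{B_1}(\kappa+|\log\delta|^{-A})(\tl+|y|^2)+\delta^{2\gamma_2}|\hh|^2
\end{align*}
for every $A$ and $0\le\zeta\in C_c^1(M')$.
\end{lemma}
\begin{proof}
The variation $\chi y$, with a cutoff $\chi$, gives $\int\tl\le\delta^{1/2}$ near $M'$. Hence tangential fields satisfy $|\int\dv X\,d\mu|\le\delta^{1/5}\|X\|_{C^1}$. Put $r=\delta^{1/(10k+10)}$. It follows that the smooth averages of $\pi_\#\mu$ at scale $r$ all equal one bounded constant, up to $o(1)$.

Let $\lambda$ be either a small constant or $r^{1/400k}$. Put $\mathsf n=\pi_\#((\tl+r|\hh|^2)\mu)$. Let $G$ be the set of $p$ with $\mathsf n(B_a(p))\le\lambda a^k$ for all $a\le r$. Its complement has area at most $C\|\mathsf n\|/\lambda$, which is small.

For $p\in G$ and $a\le r$, consider the cylinder of radius $a$ over the tangent plane at $p$. After scaling $a$ to one, $\pi$ differs there from the orthogonal projection by $O(r)$ in $C^1$. Apply Lemma \ref{const} at successive dyadic radii. We find that, in the notation of Section 4, these scaled cylinders have $\omega\le C\lambda$ and $\|\delta V\|\le Cr^{1/2}$. The integer $Q$ is the one nearest to the constant above. Letting $a\to0$, we see that a.e.\ over $G$ the projection $\pi$ has $Q$ preimages and $\tl\le C\lambda$. So $|\D_t|(G)\le C\int\lambda\tl+\kappa|y|^2$.

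Cover the complement of $G$ by Whitney balls of radii $a_i\approx\min\{r,\dist(\cdot,G)\}/100$, with a partition of unity. On each ball, $|\D_t|\le Ca_i^k$. If a ball is at distance at least $r/10$ from $G$, then $\mathsf n\ge c\lambda r^k$ on the concentric ball of radius $2r$. The tilt is too small to account for this, so such balls have total area at most $Cr\lambda^{-1}\int|\hh|^2$.

The constant $\lambda$ now gives the bounds on $|e_t|$. For the other $\lambda$, Theorem \ref{signed} applies to each remaining ball, in a cylinder centered on $G$. It bounds the contribution to $\D_t(\zeta)$ by $C_A\|\zeta\|_{C^1}\lambda|\log\lambda|^{-A}a_i^k$. Sum over $i$.
\end{proof}

\begin{lemma}\label{sheet}
Let the flow be within $\delta$ of a $\kappa_0$-graph in $B_1\times I$, with $|I|\le2$.
\begin{itemize}
\item[(1)] For $t\in I$ outside a set of measure $\delta^\gamma$, there is an integer $Q(t)$ with $|\pi_\#\mu_t-Q(t)\Hs^k|(M_t\cap B_{1-\delta^\gamma})\le\delta^\gamma$.
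\item[(2)] Let $I=(-\tau_*,0]$ with $\tau_*\le c$, and let $(0,0)\in\M$ satisfy $|\Theta(\tau)-Q|\le1/10$ for $\tau\le\tau_*$. Then the flow is $Q$-sheeted in each $P_r(X)$ with $X\in\M$, $r\ge\delta^\gamma$ and $P_{2r}(X)\subset B_1\times I$.
\end{itemize}
\end{lemma}
\begin{proof}
Part (1) follows from \eqref{mass} and Lemma \ref{fixed}. Testing (1) with $\rho_{-t}$ shows that $Q(t)=Q$ for $t\le-\delta^\gamma$, with a smaller $\gamma$. By \eqref{mass}, the mass at any time of $P_r(X)$ is pinched between the masses at nearby earlier and later times covered by (1).
\end{proof}

The next lemma is a variant of the $L^2$-$L^\infty$ estimate \cite[Proposition 6.4]{KT}.

\begin{lemma}\label{sup}
Let $(z_1,t_1)\in\M$ and $\tau_1=t_1-t_0\le r^2$. Let $M$ be a plane, or a $\kappa_0$-graph in $B_{2r}(z_1)\times[t_0,t_1]$ that is close to the flow. With $\rho=\rho_{t_1-t}(\cdot-z_1)$ and balls centered at $z_1$,
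\[
|y(z_1,t_1)|^{\frac32}\le C\!\int_{B_r}\!|y|^{\frac32}\rho\,d\mu_{t_0}+\frac C{r^2}\int_{t_0}^{t_1}\!\!\int_{B_r\setminus B_{r/2}}\!|y|^{\frac32}\rho\,d\mu_tdt+C(\tau_1\sup|f|)^{\frac32}.
\]
\end{lemma}
\begin{proof}
Let $\eta=|y|^2/2+\tau_1^2\sup|f|^2$, increased slightly so that it is positive. By \eqref{sub}, $\Box\eta\le-\frac34\tl+C\eta/\tau_1$, and $|S\nabla\eta|^2\le2\eta\tl$. So for a cutoff $\chi$ and $\psi=\chi^2\eta^{3/4}$,
\[
\Box\psi\le C\psi/\tau_1+Cr^{-2}\eta^{3/4}\mathbf 1_{B_r\setminus B_{r/2}} .
\]
Huisken's computation gives $\frac d{dt}\int\psi\rho\le\int(\Box\psi+|u|^2\psi/4)\rho$. Apply Gronwall's lemma and use that the density is at least one.
\end{proof}

In the next lemma, $\Psi(z,S)$ is smooth, affine in $S$, and compactly supported along $M_t$. The normal field $\Le\Psi$ is the first variation of $\int_{M_t}\Psi$.

\begin{lemma}\label{taylor}
With $|e_t|$ and the last integral taken over the support of $\Psi$,
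\[
\Big|\int\Psi\,d\mu_t-Q\!\int_{M_t}\!\Psi-\int\Le\Psi\cdot y\,d\mu_t\Big|\le C\|\Psi\|_{C^2}\Big(|e_t|+\int\tl+|y|^2+\delta|\hh|^2\Big).
\]
\end{lemma}
\begin{proof}
The diagonal blocks of $S-P$ are $O(\tl)$. So
\[
\Psi=\Psi(p,P)(1+h_M\cdot y)+a(p)\cdot y+S\cdot b(p)+O(\tl+|y|^2),
\]
where $b$ maps normal vectors to tangent vectors. The field $X=by$ has $\dv_SX=S\cdot b+a'(p)\cdot y+O(\tl+|y|^2)$. Since $Sh=0$, we have $|X\cdot h|\le C|y|\sqrt\tl\,|h|$. This proves the inequality with $a-a'$ in place of $\Le\Psi$. Applied to smooth normal perturbations of $Q|M_t|$, it shows that $a-a'=\Le\Psi$.
\end{proof}

Write $\langle\cdot\rangle$ for integration against $d\mu_tdt$, and put $e=e_t\,dt$.

\begin{prop}\label{energy}
Let the flow be $Q$-sheeted and within $\delta$ of a $\kappa$-graph in $P_1$, with $\mathsf f=\|f\|_2\le\delta$. Put $\mathsf H=\langle\mathbf 1_{P_1}|y|^2\rangle$. Then
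\begin{equation}\label{en}
\langle\mathbf 1_{P_{1/2}}(|\hh|^2+\tl)\rangle+|e|(P_{1/2})\le C(\mathsf H+\delta\mathsf f+\delta^3).
\end{equation}
Let $\phi$ be a function and $X$ a tangent field on $M$, supported in $P_{1/2}$, with $\|\phi\|_{10},\|X\|_{10}\le1$. For every $A$, up to errors $C_A((\kappa+|\log\delta|^{-A})\mathsf H+\delta\mathsf f+\delta^3)$,
\begin{itemize}
\item[(i)] $\langle\phi|\hh|^2-\hh\cdot\nabla\phi\rangle\le e(\partial_t\phi)$ if $\phi\ge0$;
\item[(ii)] $e(\dv X)=\langle S^\perp\cdot\nabla X-\hh\cdot X\rangle$;
\item[(iii)] $\langle\phi(\tl+y\cdot\hh)-y\cdot S^\perp\nabla\phi\rangle=0$;
\item[(iv)] $\langle2y\cdot S^\perp X-|y|^2\dv X\rangle=0$;
\item[(v)] $\langle|y|^2(\partial_t+\Delta)\phi-2\phi\tl\rangle=0$;
\item[(vi)] $e(\phi)\le\frac12\langle\phi\tl\rangle$ if $\phi\ge0$.
\end{itemize}
\end{prop}
\begin{proof}
By (H4), the distribution
\[
\mathbf m(\varphi)=\langle\partial_t\varphi+(\nabla\varphi-\varphi h)\cdot(h+S^\perp u)\rangle=\langle\Box\varphi-\varphi h\cdot(h+u)\rangle
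\]
is a nonnegative measure on $\M$. Taking $\varphi=\chi^2|y|^2$ and using \eqref{sub}, we bound the interior tilt by $C(\mathsf H+\delta\mathsf f)$.

Next substitute $h=\hh+S^\perp h_M$:
\begin{equation}\label{expand}
\begin{split}
\mathbf m(\varphi)=\big\langle\partial_t\varphi-\varphi|\hh|^2&+\hh\cdot(\nabla\varphi-2\varphi h_M-\varphi u)\\
&+(\nabla\varphi-\varphi h_M)\cdot S^\perp(h_M+u)\big\rangle .
\end{split}
\end{equation}
For any smooth field $Y$ we have $\langle\hh\cdot Y\rangle=-\langle\dv_SY+Y\cdot S^\perp h_M\rangle$. Take $\varphi=\phi(1+h_M\cdot y)$, and use this identity on everything that multiplies $\hh$ except $\nabla\phi$. We get
\[
\mathbf m(\varphi)=\langle-\varphi|\hh|^2+\hh\cdot\nabla\phi+(1+h_M\cdot y)\partial_t\phi+\Psi\rangle,
\]
with $\Psi$ affine in $S$ and $\|\Psi\|_{C^2}\le C\kappa$.

To find $\Le\Psi$, evaluate the same identity on smooth normal perturbations $M^\eps$ of $M$, with residuals $f^\eps$. By the transport formula, the left side is $-\iint(S^\perp\nabla\varphi-\varphi h)\cdot f^\eps$. The first factor vanishes on $M$, and its variation is a spatial operator of second order. The first three terms on the right add up to $\iint_M\partial_t\phi+O(\eps^2)$. Hence $\iint_M(\Psi+\partial_t\phi)=0$ and $|\Le\Psi|\le C\mathsf f$. Lemma \ref{taylor} now gives
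\begin{equation}\label{rel}
\mathbf m(\varphi)+\langle\varphi|\hh|^2-\hh\cdot\nabla\phi\rangle=e(\partial_t\phi)+O\big(\kappa(|e|+\langle\tl+|y|^2+\delta|\hh|^2\rangle)+\delta\mathsf f\big).
\end{equation}

At the times to which Lemma \ref{fixed} applies, its integer is $Q$. At the other times $|e_t|\le C\le C\delta^{\gamma_2}\int|\hh|^2$. Also $|\hh\cdot\nabla\phi|\le|\hh||\nabla\phi|\sqrt\tl$. Let $\mathsf X(a)$ be the mass of $\mathbf m+|\hh|^2d\mu_tdt$ in $P_a$. With $\phi=\chi^2$, \eqref{rel} gives
\[
\mathsf X(a)\le C(\mathsf H+\delta\mathsf f)+C\delta^{\gamma_2}\mathsf X(a')\qquad(a<a'<1).
\]
By \eqref{mass}, $\mathsf X(0.9)\le C$. Finitely many iterations prove \eqref{en}, and the same bound for $\mathbf m$. Then (i) follows from \eqref{rel}, and (vi) from Lemma \ref{fixed}.

For (ii), write the first variation along $X\circ\pi$ as
\[
0=\langle(1+h_M\cdot y)\dv X-S^\perp\cdot\nabla X+\hh\cdot X+\Psi\rangle,\qquad\|\Psi\|_{C^2}\le C\kappa .
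\]
Evaluation on $M^\eps$ shows that $\int_{M_t}\Psi=0$ and $\Le\Psi=0$, so Lemma \ref{taylor} applies. The variations $\phi y$ and $|y|^2X$ give (iii) and (iv), by \eqref{sub}. Finally, $|\mathbf m(\phi|y|^2)|\le C\delta^2\mathbf m(P_{3/4})$. Expanding $\Box(\phi|y|^2)$ and using (iv) with $X=\nabla\phi$ gives (v).
\end{proof}

These relations are linear in the test functions, so they can be summed over a partition of unity. For a positive weight $\phi$ put $\mathbf w=\hh-S^\perp\nabla\log\phi$. Then (i) and (ii) combine to the first, and (iii) becomes the second, of
\begin{equation}\label{weighted}
\langle\phi|\mathbf w|^2+\phi S^\perp\cdot\nabla^2\log\phi\rangle\le e((\partial_t+\Delta)\phi),\qquad\langle\phi(\tl+y\cdot\mathbf w)\rangle=0 .
\end{equation}
Terms from a cutoff are bounded by \eqref{en}. For $\rho=\rho_\tau(p)$, with $\tau=-t$ and $p^\perp=P^\perp p$, we have
\begin{equation}\label{kernel}
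\nabla^2\log\rho=-\frac{P+\mathrm{II}\cdot p^\perp}{2\tau},\qquad\mathcal V:=\frac{(\partial_t+\Delta)\rho}\rho=-\frac{(v+h_M)\cdot p^\perp}{2\tau}-\frac{|p^\perp|^2}{4\tau^2}.
\end{equation}

\section{Center manifolds}

Gluing local solutions that are within $\delta$ of the flow would leave a residual of order $\delta$. We reduce it to $\delta^{3/2}$ by first moving each solution to the average of the sheets.

\begin{lemma}\label{compare}
In the situation of Lemma \ref{sheet}(2) with $\tau_*=c$, two solutions within $\delta$ of the flow differ by at most $C\delta$ in $\|\cdot\|_m$ on a smaller cylinder $P^-_{c'}$. The same holds on $P_{1/4}$ if the flow is $Q$-sheeted in $P_1$.
\end{lemma}
\begin{proof}
By Lemma \ref{sheet}, they are $C\delta$-close outside a set of measure $\delta^\gamma$. In particular they are graphs over a common plane. By (P2) their difference $\xi$ satisfies $\|\xi\|_m\le C\delta+C\delta^\gamma\sup|\xi|$ on nested cylinders. Iterate finitely many times.
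\end{proof}

Call a solution \emph{$\delta$-centered} in $P_1$ if the flow is within $C\delta$ of it, and $|\langle\varphi\rangle|\le C\delta^2\|\varphi\|_{12}$ for all $\varphi\in C_c^\infty(P_1)$ that vanish on it.

\begin{lemma}\label{center}
Let the flow be $Q$-sheeted and within $\delta$ of a solution $M$ in $P_1$. Then there is a $\delta$-centered solution in $P_c$. Any two such solutions differ by at most $C\delta^{3/2}$ in $\|\cdot\|_m$ on $P_{c/10}$.
\end{lemma}
\begin{proof}
Let $\mathsf L$ be the linearization of the residual at $M$. It is a parabolic system with principal part $\partial_t-\Delta$. For a normal field $\zeta$, take $\varphi=\zeta\cdot y$ in \eqref{expand}. This gives $\mathbf m(\varphi)=\langle-\varphi|\hh|^2+\Psi\rangle$ with $\Psi$ affine in $S$. Evaluation on perturbations of $M$ shows that $\iint_M\Psi=0$ and $\Le\Psi=-\mathsf L^*\zeta$. By Lemma \ref{taylor} and \eqref{en}, the measure $\bar y=Q^{-1}\pi_\#(y\mu_t)\,dt$ satisfies $|\bar y(\mathsf L^*\zeta)|\le C\delta^2\|\zeta\|_{10}$. Its mass is $O(\delta)$.

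Let $\chi$ be a cutoff between $P_{1/4}$ and $P_{1/2}$. Solve $\mathsf Lw=[\mathsf L,\chi]\bar y$ with zero initial value. In $P_{1/5}$, $w$ is smooth, $\mathsf Lw=0$ and $\|w\|_m\le C\delta$. Schauder estimates for the adjoint problem give $|(\chi\bar y-w)(\zeta)|\le C\delta^2\|\zeta\|_{10}$. The normal graph of $w$ has residual $O(\delta^2)$, and (P1) corrects it to a solution $M'$. If $\varphi$ vanishes on $M'$, then $\varphi(z)=\nabla\varphi(p)\cdot(y-w)+O(\delta^2)$ on $\M$. So $M'$ is $\delta$-centered.

Let $g',g''$ be two centered solutions and $\xi=g'-g''$. Then $\|\xi\|_m\le C\delta$ by Lemma \ref{compare}. Test the definition with $\chi\,\xi\cdot(T^\perp z-g')$ and $\chi\,\xi\cdot(T^\perp z-g'')$, and subtract. We get $\langle\chi|\xi|^2\rangle\le C\delta^3$. By \eqref{en}, $\|\xi\|_{L^2}^2\le C\delta^3$. Now apply (P2).
\end{proof}

\begin{prop}\label{glue}
Let $\mathcal R\subset\M$. For $X\in\mathcal R$, suppose that the flow is $Q$-sheeted in the cell $P_{r(X)}(X)$, and is there within $\delta(X)$ of a solution that is a small graph over a fixed plane. Suppose that $r$ and $\delta$ change by bounded factors between intersecting cells. Then there is a smooth graph $M$ in $\bigcup P_{cr(X)}(X)$, the \emph{center manifold}, with the following properties in each $P_{cr(X)}(X)$, in units of $r(X)$. It differs from every $\delta$-centered solution by $O(\delta^{3/2})$ in $\|\cdot\|_m$, and
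\[
\|f\|_{m-2}\le C\delta^{3/2},\qquad|y|\le C\dd(P_{r(X)}(X))+C\delta^{3/2}.
\]
\end{prop}
\begin{proof}
Cover $\mathcal R$, with bounded overlap, by cells shrunk by a small fixed factor. Glue the solutions of Lemma \ref{center} by a partition of unity, and use its comparison estimate. For the bound on $|y|$, compare with the centered solution obtained from a nearly optimal one.
\end{proof}

\section{Unique continuation}

This section deals with points at which smooth solutions approximate the flow to infinite order. As for linear parabolic equations \cite{EF}, the conclusion holds on one time slice only.

\begin{thm}\label{uc}
Let $(0,0)\in\M$ have density $Q\in\mathbb N$, and let $\dd(P_r^-)=O(r^j)$ for every $j$. Then $0$ is a slice regular point of $\M_0$, with multiplicity $Q$.
\end{thm}
\begin{proof}
Fix a large $B$ and a small $\kappa$. By Lemma \ref{compare}, nearly optimal solutions at consecutive dyadic radii differ by $O(r^j)$, so their unscaled norms are bounded. After a rescaling and a rotation we may thus assume the following, with $L_0$ as large as we wish. For each $R\le4$, the flow in $P^-_R$ has distance at most $e^{-L_0}R^{10B}$ from a solution with $\|g\|_m\le\kappa$. Distances and norms are unscaled here.

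Put $L_j=2^jL_0$, $\tau_j=L_j^{-4}$, $r_0=1$ and $r_{j+1}=r_j-5/L_j\ge1/2$. Starting from the solution $g_0$ for $R=4$, we construct solutions $g_j$ on $[-\tau_j,0]$ such that
\begin{equation}\label{ind}
\begin{gathered}
\M\cap(B_{r_j}\times[-\tau_j,0])\text{ has distance at most }Ce^{-L_j}\text{ from }g_j,\\
\|g_{j+1}-g_j\|_m\le e^{-L_j/5}.
\end{gathered}
\end{equation}
This suffices. Indeed, by (P2) the maps $g_j(\cdot,0)$ converge in $C^\infty$, and $\M_0\cap B_{1/2}$ lies in the limit graph. By Lemma \ref{sheet}, $\mu_{0-}$ is $Q$ times the area measure of that graph.

{\bf The weight.} Given $g_j$, write $L=L_j$, $\delta=e^{-L}$ and $\tau=-t=\tau_{j+1}e^{-s}$ for $s\ge-2$. Define
\begin{gather*}
\alpha=\frac{(r_j-1/L)^2}{4\tau_{j+1}},\qquad\Lambda(s)=\alpha\Big(1+2s-10\log\big(1+\tfrac s{10}\big)\Big),\\
\Phi=\Lambda-\frac{|z|^2}{4\tau},\qquad\lambda^2=\frac{\alpha(3+s)}\tau .
\end{gather*}
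Then $\Lambda(-2)<-\alpha/2$, $\Lambda\le\alpha e^s$, $\alpha/2\le\Lambda'\le2\alpha$ and $\Lambda''\ge c\alpha(3+s)^{-2}$. So $\mathcal R=\M\cap\{\Phi\ge-L\}$ lies in $\{|z|<r_j-1/2L\}$. On $\mathcal R$ we have $|z|\le C\varrho$, where $\varrho=\tau\lambda\le Ce^{-s/3}$.

We use the cells $P_{1/\lambda}(X)$ with $X\in\mathcal R$. On each of them $\Phi$ has bounded oscillation. If $\tau\ge\delta^{1/3B}$, apply Lemma \ref{sheet} to $g_j$. Otherwise apply it in $P_R^-$ with $R=\tau^{1/3}$. Either way the cell is $Q$-sheeted, and it is within $\delta^{1/2}\tau^B$ of a solution of unscaled norm at most $2\kappa$. By the infinite order of approximation, there is $C_\alpha$ such that
\[
\dd(X):=\dd(P_{1/\lambda}(X))\le\delta_0:=\min\{\delta^{1/2}\tau^B,\ C_\alpha\tau^{B+\alpha}\}.
\]
Thus $\Omega=\max\{1,\ \sup_{\mathcal R}\dd^2e^\Phi\tau^2\}$ is finite.

Let $M$ be the center manifold for $\delta(X)=2\min\{\delta_0,(\Omega e^{-\Phi})^{1/2}/\tau\}$. By Lemma \ref{compare} it differs from the solutions just mentioned by $O(\lambda^m\delta_0)$. Hence its unscaled derivatives are $O(\kappa)$, and $|p^\perp|\le C\kappa\varrho^2$ and $|\nabla p^\perp|\le C\kappa\varrho$. From \eqref{kernel},
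\begin{equation}\label{V}
\begin{gathered}
\lambda^2\big|\nabla^2\log\rho+P/2\tau\big|+|\mathcal V|/\tau+|\partial_t\mathcal V|+\lambda|\nabla\mathcal V|+|\nabla^2\mathcal V|\le C\kappa\lambda^3,\\
\tau|\mathcal V|\le C\kappa\alpha .
\end{gathered}
\end{equation}

{\bf The Carleman estimate.} On $M$ put
\[
\phi=\tau e^\Lambda\rho,\qquad\beta=\Lambda'/\tau+\mathcal V,\qquad q=\beta-1/\tau .
\]
Then $(\partial_t+\Delta)\phi=q\phi$ and $q\ge0$. We first compute without errors or cutoffs. By \eqref{weighted} and (vi),
\[
\langle\phi|\mathbf w|^2\rangle\le\langle\phi\tl/2\tau\rangle+e(q\phi)\le\tfrac12\langle\beta\phi\tl\rangle .
\]
By (iii) for $\beta\phi$,
\[
\langle\beta\phi\tl\rangle=-\langle\beta\phi\,y\cdot\mathbf w\rangle\le\langle\phi|\mathbf w|^2\rangle+\tfrac14\langle\beta^2\phi|y|^2\rangle .
\]
Hence $2\langle\beta\phi\tl\rangle\le\langle\beta^2\phi|y|^2\rangle$. By (v), the left side equals $\langle(\beta q+\partial_t\beta)\phi|y|^2\rangle$. Since $\partial_t(\Lambda'/\tau)-\Lambda'/\tau^2=\Lambda''/\tau^2$, we arrive at $\langle\tau^{-2}\Lambda''\phi|y|^2\rangle\le0$.

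Now insert a cutoff that is one on $\{\Phi\ge0\}$ and zero on $\{\Phi\le-1\}$, and a cutoff near $\tau=0$. Apply Proposition \ref{energy} with $A=10$ on cells of size $c/\lambda$, in which $M$ is a $C\kappa/\lambda$-graph. There are three kinds of errors.
\begin{itemize}
\item The terms proportional to $\mathsf H$, and those from \eqref{V}, are bounded by $C\langle(\kappa\lambda^3+(L+s)^{-10}\lambda^4)\phi|y|^2\rangle$. The coefficient is at most $C(\kappa+L^{-2})\Lambda''/\tau^2$, so on $\{\Phi\ge0\}$ they are absorbed.
\item The remaining terms of Proposition \ref{energy} have density at most $C\lambda^2\phi\,\delta(X)^{5/2}\le\tau^{-k-8}\delta_0^{1/2}\Omega$.
\item In cells where $\Phi\le C$, every term is bounded by $\tau^{-k-8}\delta_0^2$. The terms from the time cutoff vanish in the limit, since $\delta_0^2e^\Phi=O(\tau^{2B})$.
\end{itemize}
Therefore $\langle\mathbf 1_{\{\Phi\ge0\}}\tau^{-2}\Lambda''\phi|y|^2\rangle\le\delta^\gamma\Omega$.

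{\bf Final step.} Suppose $\Omega>1$, and choose $X$ with $\dd(X)^2e^\Phi\tau^2>\Omega/2$. Then $\Phi(X)\ge L-1$. Apply Lemma \ref{sup} at scale $1/\lambda$ and average over the initial time. Near $X$ this gives $\lambda^2|y|^2e^\Phi\tau^2\le\delta^\gamma\Omega$, because powers of $\alpha$ are absorbed by $\delta^\gamma$ and powers of $3+s$ by $\tau$. By (P1), we can correct $M$ to a solution near $X$ at a cost $O(\delta(X)^{3/2})$. So $\dd(X)^2e^\Phi\tau^2\le\delta^\gamma\Omega$, a contradiction. Thus $\Omega=1$.

At time $-\tau_{j+1}$ and for $|z|\le r_j-2/L$, we have $\Phi\ge cL^3$ and hence $|y|\le e^{-cL^3}$. Let $g_{j+1}$ be the solution given by (P1) whose value at that time agrees with $M$ in $B_{r_j-3/L}$ and with $g_j$ outside $B_{r_j-2/L}$. The second part of \eqref{ind} holds. Lemma \ref{sup}, with $r=1/L$, bounds the distance of $\M$ from $g_{j+1}$ in $B_{r_{j+1}}\times[-\tau_{j+1},0]$ by $e^{-cL^2}\le e^{-L_{j+1}}$.
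\end{proof}

\section{Frequency functions}

Fix a point $(0,0)\in\M$. In this section $\tau=r^2=e^{-s}$. We measure the flow at scale $r$ by a function $d(s)\in(0,1]$ such that $e^{-s/2}d$ is nonincreasing and $d=1$ for $s\le0$. For an integer $J$ put
\[
\bar d(s)^2=\sup_{s'\le s}e^{-J(s-s')}d(s')^2 .
\]
Then $e^{-J\sigma}\le\bar d(s+\sigma)^2/\bar d(s)^2\le e^\sigma$ for $\sigma\geq0$. We begin with the calculus that is common to both frequencies.

\begin{lemma}\label{freq}
Suppose $\limsup e^{J_0s}d^2=\infty$. Suppose that for each $J\ge J_0$ there are functions $H,G,Z,\mathsf S$ and $\eps\to0$, defined for large $s$, with $H,Z$ locally Lipschitz and $\mathsf S\ge0$, such that
\begin{gather}
G^2\le\mathsf SH,\qquad Z'\le-\mathsf S+\eps\bar d^2,\qquad|H'+2G|\le\eps\bar d^2,\qquad Z\le G/2+\eps\bar d^2,\label{f1}\\
|Z|+|G|+H\le C\sum_{K\in\mathbb N}e^{-K}d(s-2\log K)^2+\eps\bar d^2,\label{f2}\\
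d(s+2)^2\le CH(s)+\eps\bar d^2 .\label{f3}
\end{gather}
Here $C$ is independent of $J$. Assume moreover one of the following:
\begin{itemize}
\item[(a)] $Z\ge-\eps\bar d^2$ and $\int^\infty\eps<\infty$;
\item[(b)] $0<Z\to0$, $Z'\le-\mathsf S$, and $\eps\le C_J|\log\bar d|^{-5}$ where $\bar d\le1/2$.
\end{itemize}
Put $N=4Z/H$ and $\mathsf q=(\mathsf S-NG+N^2H/4)/H$. Then, for a suitable $J$, the functions $H$, $d^2$ and $\bar d^2$ are comparable for large $s$, and
\[
N\to N_\infty\in[0,\infty),\qquad H(s+1)/H(s)\to e^{-N_\infty},\qquad\int_s^{s+1}\mathsf q\to0 .
\]
In case (a), $\int^\infty\mathsf q<\infty$. In case (b), there is an open set $\mathcal O$ on which $\bar d\to0$, with
\begin{equation}\label{two}
\int_{\mathcal O}(\mathsf q+\bar d^2)\,ds+\int_{\mathcal O^c}\frac{\mathsf S}H\,ds<\infty .
\end{equation}
\end{lemma}
\begin{proof}
Choose a large $s_1$ such that $e^{J_0s}d^2$ at $s_1+2$ is at least half its supremum over $s\le s_1+2$. By \eqref{f2} and \eqref{f3}, $\bar d^2\le CH$ and $N\le N_1$ at $s_1$, with constants that depend on $J_0$ but not on $J$. Fix $J\ge J_0+N_1+3$.

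Consider the maximal interval starting at $s_1$ on which $\bar d^2\le KH$, where $K$ is chosen below. There $N$ and $G/H$ are bounded, and \eqref{f1} gives
\begin{equation}\label{Nprime}
N'\le-4\mathsf q-N(2G/H-N)+C_K\eps\le-4\mathsf q+C_K\eps,\qquad4\mathsf q\ge(2G/H-N)^2 .
\end{equation}
In case (a), $N+C_K\int_s^\infty\eps$ is nonincreasing.

In case (b), put $l=1/|\log Z|$ and $\mathcal O=\{N>l^2\}$. On $\mathcal O$ we have $cZ\le H\le4Z/l^2$, and so $\eps+\bar d^2\le Cl^5$. Hence $G\ge Z$ there, and $-Z'\ge G^2/H\ge l^2Z/4$. Since $l'=l^2Z'/Z$, this means $l'\le-l^4/4$, which dominates the error in \eqref{Nprime}. Off $\mathcal O$ we have $\mathsf S/H\le-l^2Z'/4Z=-l'/4$. Thus the derivative of $\max\{N,l^2\}+l$ is at most minus the integrand in \eqref{two}.

In both cases $-1\le N\le N_1+1$ on the interval, if $s_1$ is large. By \eqref{Nprime}, $\int_{s'}^s(2G/H-N)^2\le N_1+2+o(1)(s-s')$. Therefore
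\[
H(s')\le Ce^{(N_1+3)(s-s')}H(s)\qquad(s_1\le s'\le s).
\]
With \eqref{f3} and the choice of $s_1$, this gives $\bar d^2\le C_1H$, with $C_1$ independent of $K$. Take $K=2C_1$; then the interval is infinite. The limits and the integral bounds follow from the monotone quantities above and from \eqref{Nprime}. Finally, the terms of \eqref{f2} with large $K$ are absorbed by $H$. Hence $d(s-C)\ge c\bar d(s)$, and so $d\ge c\bar d$.
\end{proof}

We obtain such functions from Proposition \ref{energy}. Let the density be $Q\in\mathbb N$, let $\bar d$ be small, and let $\Lambda$ be comparable to $|\log\bar d|$. Let $M$ be defined for $|z|\le4\Lambda r$ and $|s'-s|\le2$. Suppose that, in units of $r$, it is a $\bar d^{\,c}$-graph with $\|f\|_2\le\bar d^{\,4/3}$ and $|y|\le\Lambda^C\bar d$, and that the cells of size $c$ are $Q$-sheeted. Cut off $\rho$ at distance $\Lambda r$, and put $Y=\tau\hh+\frac12S^\perp Pp+\frac12y$ and
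\begin{equation}\label{defs}
H=\frac1\tau\!\int|y|^2\rho,\quad G=-\frac1\tau\!\int y\cdot Y\rho,\quad\mathsf S=\frac1\tau\!\int|Y|^2\rho,\quad Z=e_t(\rho)-\frac H4 .
\end{equation}
Mollify these in $s$ with a fixed kernel that is positive exactly on $(-1,1)$. Note that $Y=\tau\mathbf w+y/2$. By \eqref{weighted}, \eqref{kernel}, (v) and (vi), up to errors $C_A|\log\bar d|^{-A}\bar d^2$,
\[
G=\int\tl\rho-\frac H2,\qquad H'=-2G,\qquad e_t(\rho)'\le\int\Big(\frac\tl2-\tau|\mathbf w|^2\Big)\rho,\qquad e_t(\rho)\le\frac12\int\tl\rho .
\]
These give \eqref{f1} with $\eps=C_A|\log\bar d|^{-A}$. The cutoff costs only $e^{-c\Lambda^2}$, and powers of $\Lambda$ are absorbed by increasing $A$. Observe also that $\mathsf qH=\tau^{-1}\int|Y+\frac N2y|^2\rho$, with the same mollification.

\subsection{The planar frequency}
For $s>0$ let
\[
d(s)=\min\Big\{1,\ r^{1/2}+r^{-1}\inf_T\sup_{\M\cap P_r^-}|T^\perp z|\Big\}.
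\]
For a plane $T$, define $H,G,\mathsf S$ by \eqref{defs}, but now with $\rho=\chi\rho_\tau(z)$ and
\[
y=T^\perp z,\qquad Y=\tau h+\tfrac12S^\perp z+\tfrac\tau2S^\perp u .
\]
Put $Z=\Theta(\tau)-\Theta(0+)+C\tau$. Mollify in $s$, and then choose $T=T(s)$ to minimize $H$. Finally add $r$, $r/4$, $r/8$ and $r/16$ to $H$, $G$, $Z$ and $\mathsf S$ respectively. These additions satisfy \eqref{f1} exactly, and they only increase $\mathsf qH$.

\begin{lemma}\label{planar}
These functions satisfy the hypotheses of Lemma \ref{freq}, in case (b).
\end{lemma}
\begin{proof}
The statements about $Z$ in (b) follow from \eqref{huisken}. Inequality \eqref{f3} follows from Lemma \ref{sup} and H\"older's inequality, since $\int\rho_{(z_1,t_1)}^4\rho^{-3}d\mu\le C$ for the shifted kernel. For a.e.\ $s$, $H'$ equals the derivative taken with the minimizing plane held fixed.

Along scales with $\bar d$ bounded below, pass to a tangent flow. By self-similarity, $H'$, $G$ and $Z$ tend to zero, and $H\le Cd^2+o(1)$. So \eqref{f1} and \eqref{f2} hold there with $\eps\to0$.

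If $\bar d$ takes arbitrarily small values, the density is an integer by Lemma \ref{sheet}(1). At such scales, Lemma \ref{sheet}(2) applies in $P^-_{C\Lambda r}$. It shows that the optimal planes at the radii $Kr$ differ from each other, and from $T(s)$, by no more than a constant times the corresponding values of $d$ and $H^{1/2}$. Take $M=T(s)$ above. Its scaled residual is $O(r)=O(\bar d^2)$. By \eqref{en}, the two versions of $H,G,Z$ differ by $O(\Lambda^C\bar d^3)$. So \eqref{f1} holds with $\eps=C|\log\bar d|^{-5}$. Summing \eqref{en} over the cells gives \eqref{f2}.
\end{proof}

If $N_\infty=0$, we say that the point has \emph{type II}. If $N_\infty>0$, then $d\le Ce^{-cs}$, the optimal planes converge, and the density is an integer. In that case, either Theorem \ref{uc} applies or $\dd(P_r^-)$ has finite order. In the latter event we say that the point has \emph{type I}.

\subsection{The centered frequency}
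At a point of type I, redefine $d(s)=\min\{1,\dd(P_r^-)\}$. By (P1), $ce^{-Js/2}\le\bar d\le Ce^{-cs}$. Take $\Lambda=s$. Let $M$ be the center manifold for the cells $P_{cr}(X)$ with $|z|\le5sr$, and for $\delta=s^C\bar d$. Lemmas \ref{sheet} and \ref{compare} verify the conditions stated before \eqref{defs}. Define $H,G,\mathsf S,Z$ by \eqref{defs}.

\begin{lemma}\label{curved}
These functions satisfy the hypotheses of Lemma \ref{freq}, in case (a).
\end{lemma}
\begin{proof}
We have \eqref{f1} with $\eps=Cs^{-10}$. Proposition \ref{glue} and \eqref{en} give \eqref{f2}.

For \eqref{f3}, choose a time in the support of the mollifier at which the unmollified $H$ is at most $H(s)$. Use (P1) to perturb a nearly optimal solution in $P^-_{Csr}$ so that, at this time, it agrees with $M$ in $B_{sr}$. Lemma \ref{sup} with radius $sr/4$, and H\"older's inequality, give \eqref{f3}.

It remains to bound $Z$ from below. Put $\mathsf M(s)=\sup_{s'\ge s}\bar d(s')^2$. Since $Z\to0$, \eqref{f1} gives $Z\ge-Cs^{-9}\mathsf M$, and then $H'\le Cs^{-9}\mathsf M$. So $H(s')\le C\bar d(s)^2+Cs^{-8}\mathsf M(s)$ for $s'\ge s$. By \eqref{f3}, $\mathsf M(s)\le C\bar d(s)^2$ for large $s$. Hence (a) holds with $\eps=Cs^{-9}$.
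\end{proof}

\section{Partial regularity}

We now produce the planes required in Lemma \ref{rect}. The first lemma says that a nontrivial homogeneous displacement cannot be invariant in $k$ directions, even up to a multiple of itself.

\begin{lemma}\label{nosplit}
Consider a sequence of flows and numbers $d\to0$. Suppose that there are center manifolds, constructed with $\delta\le d^{9/10}$, on sets exhausting $\R^n\times I$, where $I\Subset(-\infty,0)$. Suppose that they converge to $T=\operatorname{span}(e_1,\dots,e_k)$ and that $y=O(d)$ locally. Assume that, in $L^2_{loc}(d\mu_tdt)$,
\[
S^\perp Pe_j=a_jy+\ell_j+o(d),\qquad\tau\hh+\tfrac12S^\perp Pp=-\tfrac b2y+\ell_0+o(d).
\]
Here $a_j$ and $b\ge1/2$ are bounded numbers, and the $\ell_j$ are fields on $M$ with $\|\ell_j\|_{20}=O(d)$ locally. Then $y=o(d)$ in $L^2_{loc}$.
\end{lemma}
\begin{proof}
By centering, $\langle\zeta\cdot y\rangle=o(d)$ for smooth compactly supported $\zeta$. By Lemma \ref{taylor}, also $\langle\zeta\cdot S^\perp Pe_j\rangle=o(d)$. Pairing the first relation with $\chi\ell_j/d$ shows that $\ell_j=o(d)$ for $j\ge1$. So $\tl^{1/2}=|a||y|+o(d)$.

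Pass to a subsequence on which $a$ and $b$ converge and $d^{-2}|y|^2d\mu_tdt\to\mathsf U$. From (iv), $\nabla\mathsf U=-2a\mathsf U$, so $\mathsf U=e^{-2a\cdot x}dx\,\upsilon(dt)$. In (iii), the field $\ell_0$ disappears by centering, and we get
\[
(2\tau|a|^2+a\cdot x+b)\,\mathsf U=0 .
\]
The affine function of $x$ on the left is never identically zero. Hence $\mathsf U=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $t=0$. The question is local. By Theorem \ref{uc}, every point of $\operatorname{Sing}_0$ has type I or type II. Divide these points into countably many sets $\Sigma$, on each of which the type and $J$ are the same. For type I, we also require common constants and a common starting scale in the construction of the center manifold. It suffices to find planes $\Pi_B$ for which \eqref{dini} holds on $\Sigma$.

Let $B\in\mathcal B_i$ meet $\Sigma$. Choose $z_B\in\Sigma\cap B$ and rescale $r_B$ to one. Let $d_B=\bar d(i)$ be formed at $z_B$. It is comparable to $\bar d(i)$ formed at any other point of $\Sigma\cap B$. Let $T_B$ be a plane that is optimal for the planar distance at $z_B$ and $s=i$. Let $\|\cdot\|_B$ be the $L^2$ norm for $e^{-|z-z_B|^2}d\mu_tdt$ on $\{|z-z_B|\le i/10,\ |s-i|\le1/4\}$.

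For type I, use the center manifold of $z_B$ to define
\[
\mathsf b_B(z_0)=\min_{b\in\R}d_B^{-2}\big\|\tau\hh+\tfrac12S^\perp P(p-z_0)+\tfrac b2y\big\|_B^2+|T_B^\perp(z_0-z_B)|^2 .
\]
For type II, define
\[
\mathsf b_B(z_0)=\min_\ell\Big(d_B^{-2}\big\|\tau h+\tfrac\tau2S^\perp u+\tfrac12S^\perp(z-z_0)+\ell\big\|_B^2+\|\ell\|_B^2\Big).
\]
Here $\ell=aT_B^\perp(z-z_B)+\ell'(T_Bz)$, with $a\in\R$ and $\ell'$ affine. In both cases $\mathsf b_B$ is a nonnegative quadratic polynomial in $z_0$.

Let $\lambda_1(B)\le\dots\le\lambda_n(B)$ be the eigenvalues of its quadratic part. Let $\Pi_B$ pass through a minimum point of $\mathsf b_B$ and be spanned by the first $k-1$ eigenvectors. Then $\lambda_k(B)\dist(z_0,\Pi_B)^2\le\mathsf b_B(z_0)$. So we must show that each $z_0\in\Sigma$ satisfies
\begin{equation}\label{goal}
\sum_{B\ni z_0}\mathsf b_B(z_0)<\infty,\qquad\liminf_{B\ni z_0,\ r_B\to0}\lambda_k(B)>0 .
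\end{equation}
From here on, constants may depend on $z_0$, and the quantities of Section 8 are formed at $z_0$.

{\bf Estimate for the sum.} Let $|s-i|\le1/4$. For type I, the center manifolds of $z_0$ and $z_B$ differ by $O((s^C\bar d)^{3/2})$. The last term of $\mathsf b_B$ is $O(e^{-cs})$. With $b=1+N(s)$, we get $\mathsf b_B(z_0)\le C\mathsf q(s)+Ce^{-cs}$.

For type II and $s\notin\mathcal O$, the choice $\ell=0$ gives $\mathsf b_B(z_0)\le C\mathsf S/H$. For $s\in\mathcal O$ we have $|T(s)-T_B|\le C\bar d$. So $\frac N2T(s)^\perp(z-z_0)$ is within $C\bar d^2$ of an admissible $\ell$ with $\|\ell\|_B\le C\bar d$. This gives $\mathsf b_B(z_0)\le C(\mathsf q+\bar d^2)$.

Average in $s$ and sum over $i$. Lemmas \ref{freq}--\ref{curved} give the first part of \eqref{goal}.

{\bf Estimate for $\lambda_k$.} Suppose $\lambda_k(B)\to0$ along a sequence, and move $z_0$ to the origin.

First let $d_B$ stay bounded below, so that the type is II. Then $\|S^\perp v\|_B\to0$ for $v$ in a $k$-dimensional subspace. A tangent flow thus has a constant tangent plane and is a sum of parallel planes. By self-similarity it is a multiple of one plane through the origin. Hence $d\to0$, a contradiction.

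So $d_B\to0$. For type I we use the center manifold of $z_0$. For type II we construct one in the same way, for $|s-i|\le3$ and with $\Lambda=|\log\bar d|$. It differs from $T_B$ by $O(\bar d)$ on compact sets. In both cases $|y|\le C(1+|z|)^C\bar d$.

We claim that $y$ is not $o(\bar d)$ in $L^2_{loc}$ on $\{|s-i|<1/4\}$. Otherwise the proof of \eqref{f3} in Lemma \ref{curved} gives a solution within $o(\bar d)$ of the flow in $P^-_{1/e}$. For type I this contradicts $d\ge c\bar d$. For type II, (P1) and Lemma \ref{compare} show that this solution is $O(\bar d)$-close to a plane in $\|\cdot\|_m$. So $d(i+\sigma)\le(Ce^{-\sigma/4}+o(1))\,d(i)$ for each fixed $\sigma$, with $C$ independent of $\sigma$. This contradicts $N_\infty=0$.

We now check the hypotheses of Lemma \ref{nosplit}. The subspace of small eigenvalues converges to $T=\lim T_B$. For type I this is due to the last term of $\mathsf b_B$. For type II it is due to the term $\|\ell\|_B^2$, which forces $S^\perp v\to0$.

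For type I we thus get $S^\perp Pe_j=a_jy+o(\bar d)$. For type II, substitute $z=p+y$ and $v=Pv+P^\perp v$. Then the same relation holds with an additional field $\ell_j$. This field is the sum of an affine function and a smooth field of size $O((1+|a_j|)\bar d)$. Since $\tl^{1/2}=O(\bar d)$ in $L^2_{loc}$, the affine part is $O((1+|a_j|)\bar d)$ as well. Pair the relation with $\chi y$, and use centering and the claim. This shows that $a_j$ is bounded.

The second relation of Lemma \ref{nosplit} follows from $\int_{i-1/4}^{i+1/4}\mathsf q\to0$. For type I it holds with $b=1+N_\infty$ and $\ell_0=0$. For type II it holds with $b=1$ and $\ell_0=-\tau h_M-p^\perp/2$. Lemma \ref{nosplit} now contradicts the claim. This proves \eqref{goal}, and Lemma \ref{rect} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{unit}]
Let $0$ be a time at which $V_0$ has unit density and $t\mapsto\mu_t$ is continuous. We have shown that Theorem \ref{uc} applies at all points of $\M_0$ outside a countably $(k-1)$-rectifiable set. At such a point $Q=1$. Continue the smooth slice to positive times by (P1). By Lemma \ref{sup}, the flow stays within $Ce^{-c/t}$ of this solution. By continuity of $\mu_t$, the integer in Lemma \ref{sheet}(1) equals one for small $t>0$. So the rescalings about the point converge to a static plane of multiplicity one, for both negative and positive times. The point is then regular by \cite[Proposition 9.1]{KT}.
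\end{proof}

\section{Concluding remarks}

\subsection{Sharpness}
Two static $k$-planes that cross along a $(k-1)$-plane show that the dimension in Theorem \ref{main} cannot be lowered. The next two examples are curves in $\R^2$; products give all dimensions. In both, $K\subset\R$ is a Cantor set of positive measure.

H\"older continuity of $u$ is not enough. Let $g=e^{-1/\varrho}$, where $\varrho$ is a regularized distance to $K$, and let $h$ be the curvature vector of the graph of $g$. Put $u(x,y)=-h(x)\chi(y/g(x))$, where $\chi$ is supported in $(1/2,2)$ and $\chi(1)=1$. Locally $|u|\le C|y|^\alpha$ and $|\nabla u|\le C|y|^{\alpha-1}$, so $u\in C^\alpha$ for every $\alpha<1$. The sum of the axis and the graph is a static flow, and it is singular on $K$.

Without unit density, space-time regularity can fail on a set of positive measure. Let $\psi$ be a Gevrey function of order $3/2$ whose zero set is $K$. Tychonoff's series $w=\sum\psi^{(j)}(t)x^{2j}/(2j)!$ solves the heat equation, and $w(\cdot,t)\equiv0$ exactly when $t\in K$. The axis and the graph of $w$ both move with the smooth transport term $u=(-w_xw_{xx}/(1+w_x^2),0)$. For $t\in K$, the slice of their sum is a double line, and none of its points is regular in space-time.

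\subsection{Time independent case}
A stationary integral varifold is a constant flow with $u=0$. Theorem \ref{main} then says that its singular set is countably $(k-1)$-rectifiable, which refines the dimension bound of \cite{O2}.

\subsection{What is not proved}
The argument gives no bound on $\Hs^{k-1}(\operatorname{Sing}_t)$, because the constants in \eqref{goal} depend on the point. It also leaves open whether Lipschitz continuity of $u$ suffices.

\end{document}
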